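# Domino shuffling and the Davey–Stewartson equation, with application to near-critical dimers

Claude

*Autonomous unpublished manuscript*

**Abstract.** The scaling limit of a near-critical dimer model is described by a complex mass depending on the position. Domino shuffling is a Markov chain which turns a dimer model into another one with different weights. We prove that, in the near-critical regime, shuffling makes the mass evolve by the defocusing Davey–Stewartson II equation. More precisely, we start from arbitrary weights $1+O(\delta)$ in a region of size $1/\delta$ of the square lattice and perform $t/\delta^2$ steps. For every $t>0$, the weights, the inverse Kasteleyn matrix and the height function converge, and the limiting field is the free-fermion sine-Gordon field whose mass is the solution of the equation at time $t$. No smoothness, periodicity or smallness of the mass is assumed. The main tool is an exact contour integral formula for the shuffled inverse Kasteleyn matrix. We give applications to the drifted dimer model and to the Aztec diamond.

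## 1 Introduction

Let $\mathsf G$ be the square lattice with vertices $v=v_1+iv_2\in\mathbb Z[i]$, $v_1+v_2$ odd, two vertices being adjacent when they differ by $\pm1\pm i$. A *dimer configuration* is a set of edges covering each vertex once. Let $\mathbb P$ be the Gibbs measure of maximal entropy. Given positive edge weights $\nu$, equal to $1$ outside a finite set, $\mathbb P^\nu$ is the probability measure whose density with respect to $\mathbb P$ is proportional to $\prod_{e\in \mathsf M}\nu(e)$.

*Domino shuffling* [EKLP, Pr] is defined as follows. The *cells* of step $n$ are the faces $c$ with $c_1\equiv c_2\equiv n \pmod 2$. At this step the vertices $c\pm i$ are *black* and the vertices $c\pm1$ are *white*. Let $\nu_0=\nu$. If $e,e'$ and $f,f'$ are the pairs of opposite edges of a cell $c$, set
$$D_n(c)=\tfrac12\big(\nu_n(e)\nu_n(e')+\nu_n(f)\nu_n(f')\big),\qquad \nu_{n+1}(e)=\nu_n(e')/D_n(c),\tag{1.1}$$
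and similarly for the other three edges. Let $\mathsf M_0$ have law $\mathbb P^\nu$. To obtain $\mathsf M_{n+1}$ from $\mathsf M_n$, act independently in each cell. A single dimer moves to the opposite edge, a pair of dimers is removed, and an empty cell receives a pair of opposite dimers with probability proportional to the product of their weights. Then $\mathsf M_n$ has law $\mathbb P^{\nu_n}$.

The nonlinear recursion (1.1) is a form of the octahedron recurrence [Sp], and it governs the Aztec diamond with arbitrary weights [CD]. It has been analysed for weights with special structure, such as periodic weights [GK, BD] and Gamma weights [DVP]. Our goal is to find its scaling limit for general *near-critical* weights.

At a fixed time, near-critical dimers are now well understood. Their height function is not Gaussian [Ch], and the associated tree has massive $SLE_2$ branches [BHS, Rey]. For a class of gradient drifts, Berestycki, Mason and Rey [BMR] identified the limit as a sine-Gordon field with a variable complex mass. We show that shuffling acts on such fields through an integrable dispersive equation.

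### 1.1 General results

For a black vertex $b$ and a white vertex $w$ of step $n$, let
$$\chi(b)=i^{\,n+b_2-b_1},\qquad \chi(w)=i^{\,n+1+w_2-w_1},\qquad \mathsf e(v)=(1,\chi(v)).$$
A family $\nu=\nu^\delta$ is *near-critical* if $|\nu-1|\le C\delta$, if $\nu=1$ outside the disc of radius $R/\delta$, and if there are functions $a,m$ such that, for all continuous $h$ and with the colours of step $0$,
$$\frac\delta2\sum_{wb}(\nu(wb)-1)(b-w)\,\mathsf e(b)\,h(\delta b)\longrightarrow\int (a,m)\,h .\tag{1.2}$$
Given the first two conditions, (1.2) always holds along a subsequence, with $a,m$ bounded and compactly supported. The *initial mass* is
$$q_0=m\,e^{\varphi-\bar\varphi},\qquad \varphi=\frac1{\pi z}*a .$$
Let $q$ be the solution with $q(0)=q_0$ of the *defocusing Davey–Stewartson II equation*
$$\partial_tq=i\,\partial_1\partial_2q-8i\,q\;\partial_1\partial_2\Delta^{-1}|q|^2 .\tag{1.3}$$
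It exists and is unique in $C(\mathbb R,L^2)\cap L^4(\mathbb R\times\mathbb C)$, see Appendix A.

Write $\partial,\bar\partial$ for the Wirtinger derivatives, and let
$$\mathcal D_q=\begin{pmatrix}\bar\partial&q\\ \bar q&\partial\end{pmatrix},\qquad \mathcal G_0(x,y)=\frac1\pi\,\mathrm{diag}\Big(\frac1{x-y},\frac1{\bar x-\bar y}\Big).$$
The *Green function* $\mathcal G_q(\cdot,y)$ is the fundamental solution of $\mathcal D_q$ with pole $y$ such that $\mathcal G_q(\cdot,y)-\mathcal G_0(\cdot,y)\in L^4$.

The increments of the height function are $\pm(\mathbf 1_{e\in\mathsf M_n}-\frac14)$. For $f\in C_c^\infty(\mathbb C,\mathbb C)$, define
$$H_n(f)=\sum_{e}\phi_e\big(\mathbf 1_{e\in \mathsf M_n}-\mathbb P^{\nu_n}(e)\big),\qquad \phi_{wb}=2\delta\,\mathrm{Re}\Big(\bar f\big(\delta\tfrac{b+w}2\big)(b-w)\Big).$$
By summation by parts, this is the centered height function tested against a discrete curl of $f$. Under $\mathbb P$, its variance converges to the Gaussian free field value, which we denote by $\sigma_0^2(f)$ [dT]. With $\mathbf f=\mathrm{diag}(f,\bar f)$, let
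$$T_q(x^1,\dots,x^k)=\mathrm{tr}\big[\mathbf f(x^1)\mathcal G_q(x^1,x^2)\cdots\mathbf f(x^k)\mathcal G_q(x^k,x^1)\big].$$
The *free-fermion sine-Gordon field with mass $q$*, tested against $f$, is the centered variable with cumulants
$$C_2=\sigma_0^2(f)-\int_{\mathbb C^2}(T_q-T_0),\qquad C_k=(-1)^{k-1}(k-1)!\int_{\mathbb C^k}T_q\quad(k\ge3).\tag{1.4}$$

**Theorem 1.1.** *Let $\nu$ be near-critical and let $\delta\to0$ with $\delta^2n\to t>0$.*

*(i) The weights $\nu_n$ are gauge equivalent to weights $\hat\nu_n$ which satisfy, uniformly for $\delta b$ in compact sets,*
$$\hat\nu_n(wb)=1+2\delta\,\mathrm{Re}\big(\bar q(t,\delta b)\,\chi(b)\,(b-w)\big)+o(\delta).$$

*(ii) Uniformly for $(\delta b,\delta w)$ in compact sets away from the diagonal, the inverse Kasteleyn matrix in this gauge is*
$$\hat S_n(b,w)=\tfrac\delta2\,\mathsf e(b)\,\mathcal G_{q(t)}(\delta b,\delta w)\,\mathsf e(w)^*+o(\delta).$$

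*(iii) The variables $H_n(f)$ converge, jointly in law and in moments, to the free-fermion sine-Gordon field with mass $q(t)$.*

**Remark 1.2.**

- The initial weights may vary arbitrarily from one edge to the next. The limit depends on them only through $q_0$.
- Formula (1.4) is the fermionic description of the sine-Gordon field. Its equivalence with the path integral is the Coleman correspondence (see [BW, BMR]), which we neither use nor prove.
- Discretizations of the Davey–Stewartson system with formal continuum limits are known [GHL, TD]. To our knowledge, the equation had not been obtained as a scaling limit of the dimer model. Comparable links are Painlevé III for the near-critical Ising model [WMTB] and the KP equation for one-dimensional random growth [QR].

### 1.2 Applications

**Drifted dimers.** The graph $\mathsf G$ is the double graph of the square lattice formed by the black vertices of step $0$ with $\chi(b)=i$. Let $\lambda>0$ be $C^1$ and constant outside a compact set. In the *drifted dimer model* of [Rey], the edges at these vertices carry the Doob-transformed conductances $\nu(wb)=\lambda(\delta(2w-b))/\lambda(\delta b)$. The other edges have weight $1$.

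**Corollary 1.3.** *Theorem 1.1 applies to the drifted dimer model, with $q_0=-i\,\bar\partial\log\lambda$.*

**The Aztec diamond.** For a cell $c$ of step $n-1$, let $Z_n(c)$ be the partition function, with weights $\nu$, of the Aztec diamond formed by the $n\times n$ cells of step $0$ around $c$. Its dependence on $c$ contains an oscillating term whose amplitude solves (1.3).

**Corollary 1.4.** *In the setting of Theorem 1.1, for cells $c$ of step $n$ with $\delta c$ bounded,*
$$\frac{Z_n(c+1-i)\,Z_n(c-1+i)}{Z_n(c+1+i)\,Z_n(c-1-i)}=1+8\delta\,\mathrm{Im}\big(i^{\,n+c_2-c_1}\bar q(t,\delta c)\big)+o(\delta).$$

### 1.3 Perspectives

- Theorem 1.1 concerns the law at each fixed time. We do not determine the joint law at several times, which is a question about anisotropic KPZ growth [CT].
- We treat compactly supported perturbations of the square lattice at zero slope. We expect the same equation for other liquid slopes, in a moving frame.

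### 1.4 Organization of the paper

- Section 2 recalls the Kasteleyn theory that we need.
- Section 3 proves exact formulas for the shuffled model, with no scaling assumption.
- Section 4 takes their near-critical limit and proves Theorem 1.1.
- Section 5 proves the two corollaries.
- Appendix A derives a formula for the solution of (1.3) from the results of [NRT].

## 2 Preliminaries

### 2.1 First definitions

Every vertex is considered together with its step. The letters $\varepsilon,\sigma$ denote signs, and $d=d_1+id_2$ ranges over $\{\pm1\pm i\}$.

**Kasteleyn matrices.** For adjacent vertices of step $n$, let $K(w,b)=b-w$ and $K_n(w,b)=\nu_n(wb)K(w,b)$. Let $V=K_0-K$. We call a matrix $M$ *real* if $\bar M(u,v)=\bar\chi(u)M(u,v)\chi(v)$. Products of real matrices are real. The matrices $K_n$ are real because
$$\chi(w+d)=-id_1d_2\,\chi(w).\tag{2.1}$$

**Discrete exponential functions.** For $b,w$ of step $n$, define the rational functions
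$$E_b(\zeta)=(1-\zeta)^{\frac{n+b_1}2}(1+\zeta)^{\frac{n-b_1}2}(1-i\zeta)^{-\frac{n+1-b_2}2}(1+i\zeta)^{-\frac{n+1+b_2}2},$$
$$F_w(\zeta)=(1-\zeta)^{-\frac{n+1+w_1}2}(1+\zeta)^{-\frac{n+1-w_1}2}(1-i\zeta)^{\frac{n-w_2}2}(1+i\zeta)^{\frac{n+w_2}2}.$$
They satisfy
$$E_{w+d}F_w=\frac1{(1+d_1\zeta)(1+id_2\zeta)},\tag{2.2}$$
which gives $KE=0$. They also satisfy
$$\overline{E_b(1/\bar\zeta)}=-\zeta\bar\chi(b)E_b(\zeta),\qquad \overline{F_w(1/\bar\zeta)}=-\zeta\chi(w)F_w(\zeta).$$
Call a function $\mu$ *symmetric* if $\overline{\mu(1/\bar\zeta)}=\mu(\zeta)$. For such $\mu$, for $|u|=1$ and for $b,w$ of any steps, it follows that
$$\int_0^{u\infty}\mu E_bF_w\,d\zeta=I+\chi(b)\bar\chi(w)\bar I,\qquad I=\int_0^u\mu E_bF_w\,d\zeta .\tag{2.3}$$

**The local formula.** Let $b,w$ have the same step, and let $\varepsilon=\mathrm{sgn}(b_1-w_1)$, $\sigma=\mathrm{sgn}(w_2-b_2)$. By Kenyon's formula [K2], the inverse of $K$ which vanishes at infinity is
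$$G(b,w)=\frac1{2\pi}\int_0^{u\infty}E_bF_w\,d\zeta,\tag{2.4}$$
for any $u$ in the closed quadrant spanned by $\varepsilon$ and $i\sigma$. On the segment from $0$ to $(\varepsilon+i\sigma)/\sqrt2$, the explicit expression gives
$$|E_bF_w|\le e^{-c|\zeta||b-w|}\tag{2.5}$$
for a constant $c>0$. Expanding at $\zeta=0$ and using (2.3),
$$G(b,w)=\tfrac12\,\mathsf e(b)\,\mathcal G_0(b,w)\,\mathsf e(w)^*+O(|b-w|^{-2}).\tag{2.6}$$

### 2.2 Two standard lemmas

**Lemma 2.1.** *The law of $\mathsf M_n$ is $\mathbb P^{\nu_n}$. It is determinantal with kernel $L(wb,w'b')=K_n(w,b)S_n(b,w')$, where $S_n(\cdot,w)$ is the unique solution of $K_nf=\mathbf 1_w$ vanishing at infinity. Moreover,*
$$S_0=G-GV(1+GV)^{-1}G.\tag{2.7}$$

*Proof.* For $\nu\equiv1$, the measure $\mathbb P$ is stationary [CT]. Assume that $\mathsf M_n$ has law $\mathbb P^{\nu_n}$. The density of $(\mathsf M_n,\mathsf M_{n+1})$ with respect to the uniform case is then proportional to a product over cells. If a cell contains dimers of $\mathsf M_{n+1}$, its factor is $D_n(c)$ times the product of their weights $\nu_{n+1}$. Otherwise its factor is the weight of the removed pair. In the uniform case, the removed pairs are independent and uniform given $\mathsf M_{n+1}$, so this factor averages to $D_n(c)$. This proves the first claim.

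By the local statistics formula [K1], $\det(1+GV)=\mathbb E\prod_{e\in\mathsf M}\nu(e)>0$. Differentiating in the weights gives the determinantal formula at step $0$, with $S_0$ as in (2.7). Suppose that $K_0f=0$ and $f\to0$. Then $f+GVf$ is in the kernel of $K$ and tends to $0$, so it vanishes by the maximum principle for $K^*K$. Hence $f=0$. The same argument applies to $\nu_n$. ∎

**Lemma 2.2** (Similarity principle [Ve])**.** *Let $N$ be continuous on $\mathbb C$ with limit $s$ at infinity. Assume that $\bar\partial N=a'N+m'\bar N$, with $a',m'$ bounded and supported in a disc. Then $|N|\le C|s|$, where $C$ depends only on the disc and on $\|a'\|_\infty+\|m'\|_\infty$.*

*Proof.* Let $h=\frac1{\pi z}*(a'+m'\bar N/N)$, with $\bar N/N=0$ where $N=0$. Then $Ne^{-h}$ is entire with limit $s$. ∎

## 3 From the initial weights to the shuffled Kasteleyn matrix

In this section $\nu$ is any positive weight function equal to $1$ outside a finite set. We express $\nu_n$ and $S_n$ through linear equations on the support of $V$. The construction is a finite-dimensional version of the dressing method [ZM]. It is also related to the matrix refactorizations of [CD].

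### 3.1 Transport of the inverse Kasteleyn matrix

Let $K_c$ be the $2\times2$ block of $K_n$ on a cell $c$. Its determinant is $4iD_n(c)$, so (1.1) reads
$$K_{n+1}(c+i\sigma,c+\varepsilon)=4i\sigma\varepsilon\,K_c^{-1}(c+i\sigma,c+\varepsilon).\tag{3.1}$$
A black vertex $p$ of step $n+1$ was white at step $n$, and a white vertex $r$ was black. Define
$$A_n^\varepsilon(p,b)=\tfrac\varepsilon2K_{p+\varepsilon}(p,b),\qquad B_n^\sigma(w,r)=\tfrac{i\sigma}2K_{r+i\sigma}(w,r),$$
so that $A_n^+-A_n^-=\frac12K_n$. Let
$$\alpha^\varepsilon=A_{n-1}^\varepsilon\cdots A_0^\varepsilon,\qquad \beta^\sigma=B_0^\sigma\cdots B_{n-1}^\sigma.$$
The matrix $\alpha^\varepsilon$ is real. Its row $\alpha_p^\varepsilon$ is supported on $\{b_1=p_1+\varepsilon n,\ |b_2-p_2|\le n\}$. The column $\beta_r^\sigma$ is supported on $\{w_2=r_2+\sigma n,\ |w_1-r_1|\le n\}$.

**Proposition 3.1.** *Let $p,r$ be black and white vertices of step $n$.*

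*(i) Row $r$ of $K_n\alpha^\varepsilon$ is a finite combination of rows $w$ of $K_0$ with $w_1=r_1+\varepsilon n$.*

*(ii) There is a real matrix $g$ with finitely supported rows $g_p$ such that $\alpha^+-\alpha^-=gK_0$.*

*(iii) If $\varepsilon(p_1-r_1)>0$, then $S_n(p,r)=\alpha_p^\varepsilon S_0\beta_r^\sigma$.*

*Proof.* By (3.1), any function $f_c$ on the black vertices of a cell $c$ satisfies
$$\sum_{\varepsilon}K_{n+1}(c+i\sigma,c+\varepsilon)\Big[-\tfrac{\varepsilon}2(K_cf_c)(c+\varepsilon)\Big]=-2i\sigma f_c(c+i\sigma).\tag{3.2}$$
If the $f_c$ are restrictions of one function $f$, the bracket is $(A_n^{-\varepsilon}f)(c+\varepsilon)$. The right-hand sides for the two cells containing a given vertex $r$ cancel. Therefore
$$(K_{n+1}A_n^\varepsilon f)(r)=\tfrac\varepsilon2\sum_{c=r\pm i}K_{n+1}(r,c+\varepsilon)\,(K_nf)(c+\varepsilon),$$
and (i) follows by iteration. Next,
$$\alpha^+-\alpha^-=\tfrac12\sum_{j<n}A^-_{n-1}\cdots A^-_{j+1}K_jA^+_{j-1}\cdots A_0^+ .$$
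By (i), this has the form $gK_0$. The matrix $g=(\alpha^+-\alpha^-)S_0$ is real, which proves (ii).

For (iii), fix a white vertex $r$ of step $n+1$. Let $f_c$ be the restriction of $(S_nB_n^\sigma)(\cdot,r)$ to $c$, from which we subtract $\frac{i\sigma}2\mathbf 1_r$ when $c=r+i\sigma$. Then $\sum_cK_cf_c=0$, so the bracket in (3.2) defines a single function $f'$ on the black vertices of step $n+1$. By (3.2), $K_{n+1}f'=\mathbf 1_r$. Since $f'$ vanishes at infinity, $f'=S_{n+1}(\cdot,r)$. Hence
$$S_{n+1}(p,r)=(A_n^\varepsilon S_nB_n^\sigma)(p,r)\qquad\text{unless }p+\varepsilon=r+i\sigma .$$
The condition $\varepsilon(p_1-r_1)>0$ excludes the exception. It is also inherited by every entry of $S_n$ appearing on the right, so we can iterate. ∎

### 3.2 Wave functions and the exact formulas

From now on $b,w$ denote vertices of step $0$, and $p,r$ vertices of step $n$. The *wave functions* are
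$$\mu_p^\varepsilon=\frac{\alpha_p^\varepsilon E}{E_p},\qquad \mu_r^{*\sigma}=\frac{F\beta_r^\sigma}{F_r},\qquad\text{and we set}\quad J_p=\frac{g_pVE}{E_p}.$$
Writing $b-p=v_1+iv_2$, we have
$$E_b/E_p=(1-\zeta)^{-\frac{n-v_1}2}(1+\zeta)^{-\frac{n+v_1}2}(1-i\zeta)^{\frac{n+v_2}2}(1+i\zeta)^{\frac{n-v_2}2}.\tag{3.3}$$
So the only possible pole of $\mu_p^\varepsilon$ on the Riemann sphere is $-\varepsilon$. We write $\mu_p=\mu_p^\varepsilon$ on $\{\varepsilon\,\mathrm{Re}\,\zeta>0\}$. By reality, $\mu_p^\varepsilon$ and $J_p$ are symmetric.

**Remark 3.2.** The quarter turn exchanges the colours and the matrices $A$ and $B$, and $F_{ib}(\zeta)=E_b(-i\zeta)$. Thus $\mu^{*\sigma}_{ip}(\zeta)$ equals $\mu_p^\sigma(-i\zeta)$ computed with the rotated weights. Every statement on $\mu$ has a counterpart for $\mu^*$.

**Theorem 3.3.** *Assume that all edges with $\nu\neq1$ lie within $\ell^\infty$-distance $n-2$ of $p$ and of $r$.*

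*(i) There is $s_p\in\mathbb R$ such that, for $\varepsilon\,\mathrm{Re}\,\zeta>0$ and for $\zeta=\pm i$,*
$$\mu_p^\varepsilon(\zeta)=s_p+I_p(\zeta)+\overline{I_p(1/\bar\zeta)},\qquad I_p(\zeta)=\frac1{2\pi}\int_{-1}^1J_p(i\eta)\Big(\frac1{\zeta-i\eta}+\frac{i\eta}{1-\eta^2}\Big)d\eta .$$
*Moreover, $s_p$ and $g_pV$ do not both vanish.*

*(ii) For $|w_1-p_1|<n$,*
$$g_p(w)+(g_pVG)(w)=\frac1{2\pi}\int_{\mathbb R}\mu_pE_pF_w\,d\zeta .$$

*(iii) The number $\nu_n(r,r+d)\,\mu_{r+d}(-d_1)$ does not depend on $d_2$. The number $\nu_n(r,r+d)\,\mu_{r+d}(id_2)$ does not depend on $d_1$.*

*(iv) With $\varepsilon=\mathrm{sgn}(p_1-r_1)$ and $\sigma=\mathrm{sgn}(r_2-p_2)$,*
$$S_n(p,r)=\frac1{2\pi}\int_0^{(\varepsilon+i\sigma)\infty}\mu_p^\varepsilon\mu_r^{*\sigma}E_pF_r\,d\zeta-\Gamma_pV(1+GV)^{-1}\Gamma_r^*,$$
*where $\Gamma_p(w)=\frac1{2\pi}\int_0^{\varepsilon\infty}\mu_p^\varepsilon E_pF_w\,d\zeta$ and $\Gamma_r^*(b)=\frac1{2\pi}\int_0^{i\sigma\infty}\mu_r^{*\sigma}E_bF_r\,d\zeta$.*

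*Proof.* (i) By Proposition 3.1(ii) and $KE=0$, we have $\mu_p^+-\mu_p^-=J_p$. By (3.3), $J_p$ is regular on $i\mathbb R\cup\{\infty\}$ and vanishes at $\pm i$. Extend the integral defining $I_p$ to all $\eta\in\mathbb R$. The resulting function of $\zeta$ is bounded, and it has jump $J_p$ across $i\mathbb R$ by Plemelj's formula. By Liouville's theorem it differs from $\mu_p$ by a constant $s_p$.

The substitution $\eta\mapsto1/\eta$ turns the part $|\eta|>1$ into $\overline{I_p(1/\bar\zeta)}$, and symmetry shows that $s_p$ is real. The formula extends to $\pm i$ by continuity. If $s_p=0$ and $g_pV=0$, then $\mu_p^+\equiv0$. But $\mu_p^+(i)$ is a nonzero multiple of $\alpha^+(p,p+n+in)$, which is a product of nonzero entries.

(ii) Multiply $g_p(K+V)=\alpha_p^+-\alpha_p^-$ by $G$ on the right. Then compute $\alpha_p^\varepsilon G$ from (2.4) with $u=\varepsilon$.

(iii) By Proposition 3.1(i), $(K_n\alpha^\varepsilon E)(r)=0$, since the rows of $K_0$ involved are rows of $K$. By (2.2) this reads
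$$\sum_d\frac{\nu_n(r,r+d)\,d\,\mu^\varepsilon_{r+d}(\zeta)}{(1+d_1\zeta)(1+id_2\zeta)}=0 .$$
Take the residues at $\zeta=\varepsilon$ and $\zeta=\pm i$, and use $d/(1-id_1d_2)=id_2$ and $d/(1+id_1d_2)=d_1$.

(iv) Insert (2.7) in Proposition 3.1(iii). By (2.4), $\alpha_p^\varepsilon G=\Gamma_p$ and $G\beta_r^\sigma=\Gamma_r^*$ on the support of $V$. Every pair $(b,w)$ contributing to $\alpha^\varepsilon_pG\beta^\sigma_r$ has $\varepsilon(b_1-w_1)>0$, so (2.4) applies to all of them with $u=\varepsilon$. The ray can then be turned into the open quadrant, which contains no pole. ∎

## 4 The near-critical regime: from dimers to the Davey–Stewartson equation

Let $\nu$ be near-critical and $\delta^2n\to t>0$. The rotated weights of Remark 3.2 are also near-critical. Passing to subsequences, we may assume that $n \bmod 4$ is constant. Then $\chi$ takes two opposite values on the vertices of each colour.

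### 4.1 Averaging the initial weights

Let $\Omega$ be the closed disc of radius $R+1$, and let $\mathcal V=\begin{pmatrix}a&m\\ \bar m&\bar a\end{pmatrix}$. In this subsection, functions are defined on the vertices of step $0$ in $\Omega/\delta$.

We say that $f$ *converges* to a continuous column vector $\Phi$ on $\Omega$ if $f(b)-\mathsf e(b)\Phi(\delta b)\to0$ uniformly. Similarly, $h$ converges to a continuous row vector $\Psi$ if $h(w)-\Psi(\delta w)\mathsf e(w)^*\to0$ uniformly.

**Lemma 4.1.**

*(i) If $h\to\Psi$ and $f\to\Phi$, then $\frac\delta2hVf\to\int\Psi\mathcal V\Phi$.*

*(ii) If $f$ is bounded, then $GVf$ converges along a subsequence. If $f\to\Phi$, then $GVf\to\int\mathcal G_0(\cdot,z)\mathcal V(z)\Phi(z)\,d^2z$. The same holds for $hVG$, with limit $\int\Psi(z)\mathcal V(z)\mathcal G_0(z,\cdot)\,d^2z$.*

*(iii) If $f$ converges, so does $(1+GV)^{-1}f$.*

*Proof.* Point (i) follows from (1.2) and the reality of $V$.

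For (ii), (2.6) gives
$$GVf(b)=\mathsf e(b)\int\mathcal G_0(\delta b,z)\,d\rho_\delta(z)+O(\delta\log\tfrac1\delta),$$
where $\rho_\delta$ has mass $\frac\delta2\mathsf e(w)^*(Vf)(w)=O(\delta^2)$ at $\delta w$. Cutting off $\mathcal G_0$ smoothly at distance $s$ from the diagonal changes the integral by $O(s+\delta)$. So weak convergence of $\rho_\delta$ implies uniform convergence of the integral. Weak convergence holds along a subsequence, and (i) identifies the limit when $f$ converges.

For (iii), it is enough by (ii) to show that $\Phi+\mathcal G_0\mathcal V\Phi=0$ forces $\Phi=0$. Indeed, an unbounded sequence of solutions would yield a nonzero such $\Phi$ after normalization, and so would two different subsequential limits. Such a $\Phi$ extends to $\mathbb C$ and vanishes at infinity. The functions $N=\Phi_1\pm\bar\Phi_2$ solve $\bar\partial N+aN\pm m\bar N=0$, so they vanish by Lemma 2.2. ∎

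### 4.2 Convergence of the wave functions

**Proposition 4.2.** *Let $\delta p\to x$ with $\chi(p)=\theta$ fixed. Then $s_p\ne0$ for small $\delta$, and $\hat\mu_p=\mu_p/s_p$ has the following properties.*

*(i) For $|\mathrm{Im}\,\zeta|\le|\mathrm{Re}\,\zeta|$ and $|\zeta|\le1$, we have $|\hat\mu_p(\zeta)-1|\le C\log(1+\delta/|\zeta|)$.*

*(ii) On $\{\varepsilon\,\mathrm{Re}\,\kappa>0\}$, $\hat\mu_p(\delta\kappa)$ converges to a holomorphic function $M_x^\varepsilon(\kappa)$. This function is bounded, uniformly over all $x$ with $\varepsilon x_1$ bounded from below.*

*(iii) There is a function $\Lambda_0$, independent of $\theta$, such that for $\zeta\in\{\pm1,\pm i\}$,*
$$\hat\mu_p(\zeta)=1+2\delta\,\mathrm{Re}\big[\big(\Lambda_0(x)+\theta\bar q(t,x)\big)\bar\zeta\big]+o(\delta).$$

The sequence $p$ is arbitrary, so the estimates are locally uniform in $x$ and the limits are continuous in $x$.

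*Proof.* We write $X=x-z$ and $X'=x-z'$.

*First step: compactness.* Let $b,w\in\Omega/\delta$ and $s\in[-1,1]$. For small $\delta$,
$$|E_pF_w|(s)+|E_b/E_p|(is)\le C(1-s^2)^{n/4}.\tag{4.1}$$
Indeed, each term is at most $(1-s^2)^{3n/8}(1+|s|)^{C/\delta}$, and $-ns^2/8+C|s|/\delta$ is bounded above. Moreover, if $\delta b,\delta w\to z$, then
$$(E_pF_w)(\delta\kappa)\to e^{-\kappa X-t\kappa^2},\qquad (E_b/E_p)(\delta\kappa)\to e^{\kappa X+t\kappa^2}.\tag{4.2}$$

Divide $g_p,s_p,\mu_p,J_p$ by $|s_p|+\delta^{-1}\max_{\Omega/\delta}|g_p|$, which is positive by Theorem 3.3(i). After this normalization, $g_pV=O(\delta^2)$, so $|J_p(i\eta)|\le C(1-\eta^2)^{n/4}$. In the sector of point (i), Theorem 3.3(i) then gives
$$|\mu_p(\zeta)-s_p|\le C\int_{-1}^1\frac{(1-\eta^2)^{n/4-1}}{|\zeta|+|\eta|}\,d\eta\le C\log(1+\delta/|\zeta|).\tag{4.3}$$

Along a subsequence, $s_p\to s_\infty$, and the measure with mass $(g_pV)(b)$ at $\delta b$ converges weakly to $2\rho\,d^2z$ for some bounded $\rho$. By dominated convergence,
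$$J_p(\delta\kappa)\to J(\kappa)=2\int\rho(z)e^{\kappa X+t\kappa^2}d^2z,\qquad \mu_p(\delta\kappa)\to M(\kappa)=s_\infty+\frac1{2\pi}\int_{\mathbb R}\frac{J(i\eta)}{\kappa-i\eta}\,d\eta .\tag{4.4}$$
By (2.3) and (4.1)–(4.3), the right-hand side of Theorem 3.3(ii), divided by $\delta$, converges in the sense of Section 4.1. By Lemma 4.1(ii), so does $g_p/\delta$ along a further subsequence. By reality its limit has the form $(\gamma,\theta\bar\gamma)$. Lemma 4.1 gives $\rho=a\gamma+\theta\bar m\bar\gamma$ and
$$\gamma(z)+\frac1\pi\int\frac{\rho(z')}{z'-z}\,d^2z'=\frac1{2\pi}\int_{\mathbb R}M(\kappa)e^{-\kappa X-t\kappa^2}d\kappa .\tag{4.5}$$

*Second step: reduction to a $\bar\partial$-problem.* We use the identity
$$\frac1{2\pi}\iint_{\mathbb R^2}\frac{e^{i\eta X'-\kappa X-t(\kappa^2+\eta^2)}}{\kappa-i\eta}\,d\kappa\,d\eta=\frac{1-e^{(X^2-X'^2)/4t}}{X-X'} .\tag{4.6}$$
To check it, note that $\partial_X+\partial_{X'}$ maps both sides to $-\frac1{2t}e^{(X^2-X'^2)/4t}$. Both sides also vanish when $X'=-X$, the left one by integration in polar coordinates.

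Insert (4.4) in (4.5) and apply (4.6). Since $X-X'=z'-z$, the Cauchy kernel on the left cancels. The function $N=\sqrt{4\pi t}\,e^{-X^2/4t}\gamma$ therefore satisfies
$$N=s_\infty+\frac1{\pi z}*\big(\sqrt{4\pi t}\,e^{-X^2/4t}\rho\big).$$
It extends to $\mathbb C$ as a solution of
$$\bar\partial N=aN+\theta\,\bar m\,e^{-iX_1X_2/t}\,\bar N,\qquad N(\infty)=s_\infty .\tag{4.7}$$
If $s_\infty=0$, then $\gamma=0$ by Lemma 2.2, which contradicts the normalization. So the normalized $s_p$ stays away from $0$, and we may instead normalize by $s_p=1$. Then (4.3) is point (i). By Lemma 2.2 the solution of (4.7) is unique, so the whole sequence converges. The same lemma bounds $\bar\partial N$ uniformly in $x$.

*Third step: proof of (ii).* In terms of $N$,
$$J(\kappa)=\frac1{\sqrt{\pi t}}\int\bar\partial N(z)\,e^{t(\kappa+X/2t)^2}d^2z .\tag{4.8}$$
For $\varepsilon\,\mathrm{Re}\,u>0$, let $W^\varepsilon(u)=\frac1{2\pi}\int_{\mathbb R} e^{-t\eta^2}(u-i\eta)^{-1}d\eta$. Shifting the contour shows that $W^\varepsilon$ extends to an entire function, bounded on each half-plane $\varepsilon\,\mathrm{Re}\,u\ge -C$. It also gives
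$$M_x^\varepsilon(\kappa)=1+\frac1{\sqrt{\pi t}}\int\bar\partial N(z)\,W^\varepsilon(\kappa+X/2t)\,d^2z,$$
and (ii) follows.

*Fourth step: proof of (iii).* For $\zeta\in\{\pm1,\pm i\}$, the kernel in $I_p$ is $O((1-\eta^2)^{-1})$ and equals $\bar\zeta$ at $\eta=0$. Hence $I_p(\zeta)=\delta\Lambda\bar\zeta+o(\delta)$, where by (4.8)
$$\Lambda=\frac1{2\pi}\int_{\mathbb R}J(i\eta)\,d\eta=\frac1{2\pi t}\int\bar\partial N .$$
Let $Q=\bar q_0e^{-iX_1X_2/t}$, and let $N_1,N_2$ be as in (A.1). Since $|\theta|=1$, the solution of (4.7) is $N=e^\varphi(N_1+\theta N_2)$. Comparing the coefficients of $1/z$ at infinity,
$$\Lambda=\frac1{2\pi t}\int(a+Q\bar N_2)+\frac\theta{2\pi t}\int Q\bar N_1 .$$
We call the first term $\Lambda_0(x)$. The second is $\theta\bar q(t,x)$ by Proposition A.3. ∎

### 4.3 Convergence of the weights

*Proof of Theorem 1.1(i).* Fix $r$ and let $p=r+d$. Theorem 3.3(iii) determines the four numbers $\nu_n(rp)s_p$, up to a common factor, in terms of the values of $\hat\mu_p$ at $\pm1,\pm i$. Insert Proposition 4.2(iii). The terms containing $\Lambda_0$ cancel from each relation.

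By (2.1), $\chi(p)(d-d_1)=d_1\chi(r)$ does not depend on $d_2$, and $\chi(p)(d-id_2)=-id_2\chi(r)$ does not depend on $d_1$. So the numbers $1+2\delta\,\mathrm{Re}(\bar q\chi(p)d)$ satisfy the relations up to $o(\delta)$. Hence there is a real $s'_r\neq0$ such that
$$\hat\nu_n(rp):=\nu_n(rp)\,s_p/s_r'=1+2\delta\,\mathrm{Re}\big(\bar q(t,\delta p)\chi(p)d\big)+o(\delta).$$
These numbers are positive, so the $s_p$ and $s_r'$ have a common sign and define a gauge transformation. We apply it in a disc whose rescaled radius tends slowly to infinity. ∎

### 4.4 Convergence of the inverse Kasteleyn matrix

*Proof of Theorem 1.1(ii).* Let $s_r^*$ be the analogue of $s_p$ given by Remark 3.2. Let $\tilde S(p,r)=S_n(p,r)/(s_ps_r^*)$. It is given by Theorem 3.3(iv) with the normalized wave functions.

*First step: bounds.* Let $\delta p\to x$ and $\delta r\to y$, with $\chi(p)=\theta$, $\chi(r)$, $\varepsilon$ and $\sigma$ fixed. By (2.3), (4.1) and Proposition 4.2, $\Gamma_p/\delta$ converges to $(\Gamma,\theta\bar\Gamma)$, where
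$$\Gamma(z)=\frac1{2\pi}\int_0^{\varepsilon\infty}M_x^\varepsilon(\kappa)e^{-\kappa(x-z)-t\kappa^2}d\kappa .\tag{4.9}$$
Similarly $\Gamma_r^*/\delta$ converges. By Lemma 4.1, the second term of Theorem 3.3(iv), divided by $\delta$, tends to $-2\int(\Gamma,\theta\bar\Gamma)\mathcal V\Phi$. Here $\Phi$ depends only on $y$, $\sigma$ and $\chi(r)$.

Compare the first term with (2.4), using (2.3), (2.5) and Proposition 4.2(i). For $\delta p,\delta r$ bounded, we get
$$|\tilde S(p,r)-G(p,r)|\le C\delta\log\Big(2+\frac1{\delta|p-r|}\Big).\tag{4.10}$$
Let $\hat K_n$ be the Kasteleyn matrix of $\hat\nu_n$. Its inverse is $\hat S_n(p,r)=s_r's_r^*\tilde S(p,r)$. The identity $(\hat K_n\hat S_n)(r,r)=1$ and (4.10) give $s_r's_r^*=1+O(\delta\log\frac1\delta)$. So (4.10) also holds for $\hat S_n$. In particular, $|\hat S_n(p,r)|\le C/|p-r|$.

*Second step: the limit and its decay.* Let $x\neq y$. The part $|\zeta|\le1$ of the first term, divided by $\delta$, tends to
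$$\frac1{2\pi}\int_0^{(\varepsilon+i\sigma)\infty}M_x^\varepsilon(\kappa)M_y^{*\sigma}(\kappa)e^{-\kappa(x-y)}d\kappa .\tag{4.11}$$
Thus $\hat S_n/\delta$ converges, locally uniformly off the diagonal in each of the four closed regions given by $(\varepsilon,\sigma)$. Since $\chi(p)$ and $\chi(r)$ each take two values, the limit can be written uniquely as $\frac12\mathsf e(p)\mathcal G(x,y)\mathsf e(r)^*$.

Fix $y$ and let $x\to\infty$. We have $\varepsilon x_1\ge\varepsilon y_1$, so $M_x^\varepsilon$ stays bounded, and (4.11) is $O(1/|x|)$. In (4.9), turn the ray by $\pi/8$ towards $i\sigma$. On the new ray, $\mathrm{Re}\,\kappa^2\ge c|\kappa|^2$ and $\mathrm{Re}(\kappa(x-y))\ge c|\kappa||x-y|$. So $\Gamma=O(1/|x|)$ on $\Omega$. Together with (4.10), this gives $\mathcal G(\cdot,y)-\mathcal G_0(\cdot,y)\in L^4$.

*Third step: identification.* Let $\Psi$ be a smooth compactly supported row vector, and write $q=q(t)$. Theorem 1.1(i), Equation (2.1) and a Taylor expansion give
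$$\sum_{r}\Psi(\delta r)\mathsf e(r)^*\hat K_n(r,p)=8\delta\,\Psi'(\delta p)\,\mathsf e(p)^*+o(\delta),\qquad \Psi'=(-\bar\partial\Psi_1+\bar q\Psi_2,\ q\Psi_1-\partial\Psi_2).$$
Multiply by $\hat S_n$ on the right. The black vertices have density $1/4$, and $\mathsf e(p)^*\mathsf e(p)$ averages to the identity. Using $|\hat S_n|\le C/|p-r|$, we obtain
$$\int\Psi'(x)\mathcal G(x,y)\,d^2x=\Psi(y).$$
So $\mathcal G(\cdot,y)$ is a fundamental solution of $\mathcal D_q$. It is the only one in its class. Indeed, if $\mathcal D_q\Phi=0$ with $\Phi\in L^4$, then $\Phi_1\pm\bar\Phi_2=0$ by Theorem A.1(i). ∎

### 4.5 Convergence of the height function

*Proof of Theorem 1.1(iii).* Let $L$ be the kernel of Lemma 2.1 in the gauge $\hat\nu_n$. For $k\ge2$, the $k$-th cumulant of the linear statistic $H_n(f)$ is
$$(-1)^{k-1}(k-1)!\,\mathrm{Tr}(\phi L)^k$$
plus a fixed linear combination of the traces $\mathrm{Tr}(\phi^{k_1}L\cdots\phi^{k_l}L)$ with $l<k$ and $\sum k_j=k$.

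The function $\phi$ is $O(\delta)$ and is supported on $O(\delta^{-2})$ edges. On these edges, $|L(e,e')|\le C/(1+\mathrm{dist}(e,e'))$. So a trace with $l$ factors is $O(\delta^{k-2}\log\frac1\delta)$ for $l\le2$, and $O(\delta^{k-l})$ for $l\ge3$. For $k\ge3$, only $\mathrm{Tr}(\phi L)^k$ survives.

The measure with mass $\frac\delta2\phi_{rp}\,\mathsf e(r)^*\hat K_n(r,p)\mathsf e(p)$ at each rescaled edge converges weakly to $\mathbf f\,d^2x$. By Theorem 1.1(ii) and dominated convergence, $\mathrm{Tr}(\phi L)^k\to\int T_{q(t)}$ for $k\ge3$.

For $k=2$, subtract the variance under $\mathbb P$. The term $\sum_e\phi_e^2(L(e,e)-\frac14)$ tends to $0$ by (4.10). By (4.10) again, the summand in the difference of the two traces $\mathrm{Tr}(\phi L)^2$ is at most
$$C\delta^4\,\frac{\log(2+1/h)}{h},\qquad h=\delta\,(1+\mathrm{dist}(e,e')).$$
This singularity is integrable, so the difference tends to $\int(T_{q(t)}-T_0)$.

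All cumulants thus converge to (1.4). On a bounded set, the kernel $1/|x-y|$ defines an operator of Schatten class $3$, so $|C_k|\le C^kk!$. The limit is therefore determined by its moments. Joint convergence follows from real linearity in $f$. ∎

## 5 Application to drifted dimers and to the Aztec diamond

*Proof of Corollary 1.3.* On the half of the edges where $\chi(b)=i$, we have
$$\nu(wb)=1-4\delta\,\mathrm{Re}\big((b-w)\,\partial\log\lambda(\delta b)\big)+o(\delta).$$
Hence (1.2) holds with $a=-\bar\partial\log\lambda$ and $m=ia$. The function $\varphi=\log(\lambda(\infty)/\lambda)$ is real, so $q_0=m$. ∎

*Proof of Corollary 1.4.* The argument is the usual link between face weights and the octahedron recurrence [Sp]. Propp's reduction [Pr] gives
$$Z_n(c';\nu_0)=2^n\Big(\prod D_0\Big)Z_{n-1}(c';\nu_1),$$
where the product runs over the cells of the diamond. Let $e_d$ be the edge of the cell $c+nd$ lying in direction $d$ from its center, and consider
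$$\prod_d\big(\nu_0(e_d)/Z_n(c+d;\nu_0)\big)^{d_1d_2}.$$
In the reduction, all factors $D_0$ cancel except those of the four cells $c+nd$. By (1.1), the product is therefore unchanged when $(n,\nu_0)$ is replaced by $(n-1,\nu_1)$. After $n$ steps, it is the alternating product of $\nu_n$ around $c$.

This alternating product is gauge invariant, so it equals $1+8\delta\,\mathrm{Im}(i^{\,n+c_2-c_1}\bar q(t,\delta c))+o(\delta)$ by Theorem 1.1(i). Finally, $\nu_0(e_d)=1$ for small $\delta$. ∎

## Appendix A. The Davey–Stewartson II equation

### A.1 The scattering transform

For $Q$ bounded and compactly supported, let $N_1=N_1[Q]$ and $N_2$ be the unique continuous solutions of
$$\bar\partial N_1=Q\bar N_2,\qquad\bar\partial N_2=Q\bar N_1,\qquad (N_1,N_2)(\infty)=(1,0).\tag{A.1}$$
They exist by the Fredholm alternative and Lemma 2.2 applied to $N_1\pm N_2$. Multiplying $Q$ by a constant of modulus one does not change $N_1$. Let $U(t)=e^{it\partial_1\partial_2}$, which is convolution with $(2\pi t)^{-1}e^{ix_1x_2/t}$ for $t>0$.

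**Theorem A.1** (Nachman, Regev and Tataru [NRT, Theorems 1.1, 1.4 and 1.6])**.**

*(i) If $q\in L^2$, $u\in L^4$ and $\bar\partial u+q\bar u=0$, then $u=0$.*

*(ii) For $f\in L^2$, Equation (1.3) has a unique solution $q\in C(\mathbb R,L^2)\cap L^4(\mathbb R\times\mathbb C)$ with $q(0)=f$.*

*(iii) There is $f_+\in L^2$ such that $\|q(t)-U(t)f_+\|_2\to0$ as $t\to\infty$. For $f$ bounded and compactly supported, its Fourier transform is*
$$\int e^{-ik\cdot z}f_+\,d^2z=\int e^{-ik\cdot z}f\;N_1[\bar fe^{ik\cdot z}]\,d^2z .$$

Point (i) is stated there for $u\in\dot H^{1/2}$. This follows from our assumption, since $q\bar u\in L^{4/3}\subset\dot H^{-1/2}$.

**Remark A.2.** Our coordinates differ from those of [NRT] by complex conjugation, a rotation of angle $\pi/4$ and a factor $2$ in time. Moreover, the equation is printed in [NRT] with the coupling constant of [Per], where the solution is twice the potential of the $\bar\partial$-problem. Equation (1.3) is the equation for the potential itself.

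Its coefficient can be checked directly. Let $\bar\partial P=2\partial|q|^2$ and consider
$$\partial_t\psi_1=(P-\partial^2)\psi_1+q\bar\partial\psi_2-(\bar\partial q)\psi_2,\qquad \partial_t\psi_2=(\bar P-\bar\partial^2)\psi_2+\bar q\partial\psi_1-(\partial\bar q)\psi_1 .$$
Compatibility with $\mathcal D_q\psi=0$ reads $\partial_tq=(\bar\partial^2-\partial^2)q+(P-\bar P)q$, which is (1.3).

### A.2 A formula for the solution at finite time

We combine Theorem A.1 with the pseudo-conformal invariance of the equation [GS, Oz].

**Proposition A.3.** *Let $q_0$ be bounded and compactly supported, and let $t>0$. Then $q(t)$ has the continuous version*
$$q(t,x)=\frac1{2\pi t}\int\bar Q\,N_1[Q]\,d^2z,\qquad Q(z)=\bar q_0(z)\,e^{-i(x_1-z_1)(x_2-z_2)/t}.$$

*Proof.* For $\tau\ge0$ and $\ell=1+\tau/t$, set
$$\tilde q(\tau,z)=\ell^{-1}q(\tau/\ell,z/\ell)\,e^{iz_1z_2/(t+\tau)}.$$
This transformation preserves the $L^2$ norm, the space-time $L^4$ norm and the linear equation. It also preserves (1.3), because $\partial_1\partial_2\Delta^{-1}$ commutes with dilations. So $\tilde q$ is the solution with initial value $f=q_0e^{iz_1z_2/t}$.

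As $\tau\to\infty$ we have $\tau/\ell\to t$. Hence $\tilde q$ is asymptotic in $L^2$ to the transform of the linear solution $U(\cdot-t)q(t)$. This means that $f_+=e^{iz_1z_2/t}U(-t)q(t)$. Applying the kernel of $U(t)$ gives
$$q(t,x)=\frac{e^{ix_1x_2/t}}{2\pi t}\int e^{-i(x_2z_1+x_1z_2)/t}f_+(z)\,d^2z .$$
Theorem A.1(iii) with $k=(x_2,x_1)/t$ gives the formula almost everywhere. Its right-hand side is continuous in $x$, since the solution of (A.1) depends continuously on $Q$. ∎

## References

[BD] A. Borodin, M. Duits, *Biased 2×2 periodic Aztec diamond and an elliptic curve*, Probab. Theory Related Fields (2023).

[BHS] N. Berestycki, L. Haunschmid-Sibitz, *Near-critical dimers and massive SLE*, arXiv:2203.15717.

[BMR] N. Berestycki, S. Mason, L. Rey, *Massive holomorphicity of near-critical dimers and sine-Gordon model*, arXiv:2603.06498.

[BW] R. Bauerschmidt, C. Webb, *The Coleman correspondence at the free fermion point*, J. Eur. Math. Soc. (2024).

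[CD] S. Chhita, M. Duits, *On the domino shuffle and matrix refactorizations*, arXiv:2208.01344.

[Ch] S. Chhita, *The height fluctuations of an off-critical dimer model on the square grid*, J. Stat. Phys. (2012).

[CT] S. Chhita, F. Toninelli, *A (2+1)-dimensional anisotropic KPZ growth model with a smooth phase*, arXiv:1802.05493; *The domino shuffling algorithm and anisotropic KPZ stochastic growth*, arXiv:1906.07231.

[dT] B. de Tilière, *Scaling limit of isoradial dimer models and the case of triangular quadri-tilings*, Ann. Inst. H. Poincaré Probab. Statist. (2007).

[DVP] M. Duits, R. Van Peski, *The Gamma-disordered Aztec diamond*, preprint (2025).

[EKLP] N. Elkies, G. Kuperberg, M. Larsen, J. Propp, *Alternating-sign matrices and domino tilings*, J. Algebraic Combin. (1992).

[GHL] Gegenhasi, X.-B. Hu, D. Levi, *On a discrete Davey–Stewartson system*, arXiv:nlin/0604066.

[GK] A. Goncharov, R. Kenyon, *Dimers and cluster integrable systems*, Ann. Sci. Éc. Norm. Supér. (2013).

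[GS] J.-M. Ghidaglia, J.-C. Saut, *On the initial value problem for the Davey–Stewartson systems*, Nonlinearity (1990).

[K1] R. Kenyon, *Local statistics of lattice dimers*, Ann. Inst. H. Poincaré Probab. Statist. (1997).

[K2] R. Kenyon, *The Laplacian and Dirac operators on critical planar graphs*, Invent. Math. (2002).

[NRT] A. Nachman, I. Regev, D. Tataru, *A nonlinear Plancherel theorem with applications to global well-posedness for the defocusing Davey–Stewartson equation and to the inverse boundary value problem of Calderón*, Invent. Math. (2020), arXiv:1708.04759.

[Oz] T. Ozawa, *Exact blow-up solutions to the Cauchy problem for the Davey–Stewartson systems*, Proc. Roy. Soc. London A (1992).

[Per] P. Perry, *Global well-posedness and long-time asymptotics for the defocussing Davey–Stewartson II equation in $H^{1,1}(\mathbb C)$*, J. Spectr. Theory (2016).

[Pr] J. Propp, *Generalized domino-shuffling*, Theoret. Comput. Sci. (2003).

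[QR] J. Quastel, D. Remenik, *KP governs random growth off a 1-dimensional substrate*, Forum Math. Pi (2022).

[Rey] L. Rey, *The Doob transform and the tree behind the forest, with application to near-critical dimers*, arXiv:2401.13599.

[Sp] D. Speyer, *Perfect matchings and the octahedron recurrence*, J. Algebraic Combin. (2007).

[TD] T. Tsuchida, A. Dimakis, *On a (2+1)-dimensional generalization of the Ablowitz–Ladik lattice and a discrete Davey–Stewartson system*, arXiv:1103.4953.

[Ve] I. N. Vekua, *Generalized analytic functions*, Pergamon (1962).

[WMTB] T. T. Wu, B. McCoy, C. Tracy, E. Barouch, *Spin-spin correlation functions for the two-dimensional Ising model: exact theory in the scaling region*, Phys. Rev. B (1976).

[ZM] V. Zakharov, S. Manakov, *Construction of higher-dimensional nonlinear integrable systems and of their solutions*, Funct. Anal. Appl. (1985).
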